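# A Bott formula for jet differentials. The cohomology of twisted Green–Griffiths bundles on projective spaces.

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine every cohomology group $H^i(\mathbf P^N,E_{k,n}(d))$ of the twisted Green–Griffiths bundles of projective space, as a representation of $\mathrm{GL}_{N+1}$, for all orders $k$, weights $n$ and twists $d$. The answer is an explicit formula, whose case $i=0$ contains the Schmidt–Kolchin conjecture. For $i<N$, the $i$th cohomology, summed over all weights, consists of exactly $\binom ki$ copies of the space of global sections. We deduce sharp vanishing theorems, the Castelnuovo–Mumford regularity of $E_{k,n}$, and a Lefschetz theorem for complete intersections. The proof deforms the problem to the Koszul–BGG complex of a rational Cherednik algebra, whose homology was computed by Etingof, Gorsky and Losev.

## Introduction.

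This paper computes all the cohomology groups of the twisted Green–Griffiths bundles of complex projective space. We begin with notation that stays fixed until the end.

Let $N\ge1$ and $k\geq1$ be integers, and put $r:=k+1$. Let $U:=H^0(\mathbf P^N,\mathcal O(1))$, with basis $X_0,\dots,X_N$. For a complex manifold $Y$, let $E_{k,n}Y$ be the Green–Griffiths bundle of order $k$ and weight $n$ [GG80, Dem97]. Its local sections are the polynomials of weight $n$ in the first $k$ derivatives of a germ of curve, where an $m$th derivative has weight $m$. Thus $E_{k,0}Y=\mathcal O_Y$, and $E_{k,n}Y=0$ for $n<0$. We abbreviate $E_{k,n}\mathbf P^N$ to $E_{k,n}$.

**Problem.** *Determine the $\mathrm{GL}(U)$-modules $H^i(\mathbf P^N,E_{k,n}(d))$ for all $i,k,n,d$.*

For $k=1$ the bundle is $S^n\Omega$, and Bott's theorem [Bot57] gives the answer.

For $i=0$, Etesse [Ete23] identified the global sections with differentially homogeneous polynomials. He proved that their total dimension is $(N+1)^d$ when $k\geq d-1$. This settled the conjecture of Schmidt [Sch79] and Kolchin [Kol92], which Reinhart [Rei99] had proved for $N=1$. Chen and Merker [CM24] gave a second proof. Etesse also asked for closed formulas for the individual spaces of sections. In [Ete24] he related them, for every $k$, to the rings of De Concini and Procesi [DP81], whose graded characters are known [GP92].

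For $k\ge2$ and $i\geq1$, we know of no earlier formula. The standard tool is the Green–Griffiths filtration, whose graded pieces are tensor products of symmetric powers of $\Omega$. It gives Euler characteristics and upper bounds, but it does not detect cancellations between the pieces. On manifolds of general type too, the higher cohomology is estimated rather than computed [Dem11, Mer15].

We solve the Problem completely. For $d\geq0$, write
$$d=\ell r-u,\qquad \ell\geq1,\quad 0\le u\le r .$$
When there are two such expressions, either may be used. The sequence
$$\mu=(\mu_1,\dots,\mu_r):=(\underbrace{\ell,\dots,\ell}_{r-u},\underbrace{\ell-1,\dots,\ell-1}_{u})$$
divides $d$ into $k+1$ parts as evenly as possible. The first result extends the Schmidt–Kolchin count to every order and every cohomological degree below $N$.

**Theorem 1.** *For $d\geq0$ and $0\le i<N$, there is an isomorphism of $\mathrm{GL}(U)$-modules*
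$$\bigoplus_{n\geq0}H^i(\mathbf P^N,E_{k,n}(d))\simeq\big(S^{\mu_1}U\otimes\dots\otimes S^{\mu_{k+1}}U\big)^{\oplus\binom ki}.$$
*In particular,*
$$\sum_{n\ge0}\dim H^i(\mathbf P^N,E_{k,n}(d))=\binom ki\prod_{j=1}^{k+1}\binom{N+\mu_j}{N},$$
*which equals $\binom ki(N+1)^d$ when $k\geq d-1$.*

Separating the weights takes more notation. Characters of $\mathrm{GL}(U)$ are written in variables $x_0,\dots,x_N$. Put $(q)_m:=(1-q)\cdots(1-q^m)$, and let $\binom{m}{g}_q$ be the Gaussian binomial coefficient. Define
$$\sum_{m\in\mathbb Z}\theta_mz^m:=\prod_{j}\prod_{m\geq0}\frac1{1-q^mx_jz},\qquad \Theta_\alpha:=\det\big(\theta_{\alpha_j-j+j'}\big)_{1\le j,j'\le M}.$$
Here $\alpha=(\alpha_1,\alpha_2,\dots)$ is a finitely supported sequence of natural numbers, and $M$ is any integer beyond its support. Let $|\alpha|$ be the sum of the entries of $\alpha$, and $\#\alpha$ the number of its nonzero entries. For two such sequences, put
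$$\varepsilon(\beta,\gamma):=\sum_j(j-1)\beta_j+\sum_{j<j'}\big(\ell\beta_j\beta_{j'}-\gamma_j\gamma_{j'}\big).$$
Finally, set $P_{i,d}:=0$ for $d<0$, and for $d\geq0$ set
$$P_{i,d}:=(q)_u(q)_{r-u}\sum_{\substack{|\beta|=r,\ |\gamma|=u\\ 0\le\gamma_j\le\beta_j}}\binom{\#\beta-1}{i}\,q^{\varepsilon(\beta,\gamma)}\prod_j\binom{\beta_j}{\gamma_j}_{\!q}\ \Theta_{\ell\beta-\gamma}.$$
Since $\varepsilon(\beta,\gamma)\geq\sum(j-1)\beta_j$, each power of $q$ receives finitely many contributions.

**Theorem 2 (Bott formula for jet differentials).** *Let $d\in\mathbb Z$. For $0\le i<N$,*
$$\sum_{n\geq0}\operatorname{ch}H^i(\mathbf P^N,E_{k,n}(d))\,q^n=P_{i,d}.$$
*In the top degree,*
$$(-1)^N\sum_{n\geq0}\operatorname{ch}H^N(\mathbf P^N,E_{k,n}(d))\,q^n=\sum_{j=0}^N\frac{x_j^d}{\prod_{j'\neq j}\prod_{m=0}^k(1-q^mx_{j'}/x_j)}-\sum_{i<N}(-1)^iP_{i,d}.$$

This formula is precise enough to locate the cohomology. For $d\geq0$ and $0\le i\le k$, put
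$$w_i:=\sum_{j=1}^i\big(j+\mu_1+\dots+\mu_{r-j}\big),\qquad\omega:=kd+\binom{k+1}2 .$$

**Theorem 3.**

1. *Let $d\geq0$ and $0\le i\le\min(k,N-1)$. Then $H^i(\mathbf P^N,E_{k,n}(d))=0$ unless $w_i\le n\le\omega-w_{k-i}$. The group is nonzero at the lower end of this interval, and also at the upper end if $k-i\le N$.*
2. *If moreover $k-i<N$, then $H^i(\mathbf P^N,E_{k,n}(d))\simeq H^{k-i}(\mathbf P^N,E_{k,\omega-n}(d))$.*
3. *Let $N\geq2$, $n\geq0$ and $d\in\mathbb Z$. Then $H^N(\mathbf P^N,E_{k,n}(d))\ne0$ if and only if $n\geq d+N+1$.*
4. *For $n\geq1$, the Castelnuovo–Mumford regularity of $E_{k,n}$ is $n+\lceil n/k\rceil$. This is also the least twist for which $E_{k,n}$ is globally generated.*

In low degrees the computation passes to complete intersections.

**Theorem 4.** *Let $Y\subset\mathbf P^N$ be a smooth complete intersection of $c\geq1$ hypersurfaces, of degrees $\delta_1,\dots,\delta_c$. Let $0\le i<\dim Y-ck$.*

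1. *If $d<\min_j\delta_j$, restriction is an isomorphism $H^i(\mathbf P^N,E_{k,n}(d))\to H^i(Y,E_{k,n}Y(d))$. Hence Theorems 1 and 2 compute the latter group.*
2. *For every $d$, the group $H^i(Y,E_{k,n}Y(d))$ vanishes when $n>kd+\binom{k+1}2$.*

The case $i=d=0$ is the vanishing theorem of Diverio [Div08], which he deduced from that of Brückmann and Rackwitz [BR90].

The proof runs as follows. A resolution of $E_{k,n}$ by sums of line bundles reduces the Problem to the Koszul homology of the power sums $p_1,\dots,p_k$ on $(\mathbb C[t]/t^r)^{\otimes d}$. In degree zero this reduction is Etesse's.

We then replace $t^r$ by a general monic polynomial. This kind of deformation is familiar from [Han86, GP92, FL99]. It gives a lower bound for the homology, and the difficulty is to show that the homology does not jump. When $d=\ell r$, extracting an $\ell$th root turns the deformed complex into the Koszul–BGG complex of the rational Cherednik algebra with parameter $1/\ell$. The theorems of Etingof, Gorsky and Losev [EGL15] then apply, and they are the one deep external input. To reach an arbitrary twist, we add $u$ antisymmetrized tensor factors and absorb them into the base of the deformation.

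### Organization of the paper.

Section 1 collects what we need on symmetric functions (1.1), Koszul complexes (1.2) and Cherednik algebras (1.3).

Section 2 is algebraic. Section 2.1 introduces the Koszul homology to be computed. Section 2.2 treats the deformation when $k+1$ divides $d$, and Section 2.3 treats every $d$. Section 2.4 gives the solution.

Section 3 returns to geometry. Section 3.1 builds the resolution, Section 3.2 proves Theorems 1 to 3, and Section 3.3 proves Theorem 4.

Two combinatorial lemmas are proved in Appendices A and B.

## 1. Preliminaries.

### 1.1. Symmetric functions and symmetric groups.

Everything recalled here can be found in [Mac95, Chapter I]. Outside Section 3 we use infinitely many variables $x_0,x_1,\dots$, so that $\theta_m$, $\Theta_\alpha$ and $P_{i,d}$ are power series in $q$ whose coefficients are symmetric functions. Setting $x_j=0$ for $j>N$ recovers the series of the Introduction.

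Let $[\nu]$ be the irreducible representation of the symmetric group $\Sigma_d$ attached to a partition $\nu$ of $d$. The Frobenius characteristic $\operatorname{Fr}$ is additive and sends $[\nu]$ to the Schur function $s_\nu$. For a graded module, $\operatorname{Fr}M:=\sum_nq^n\operatorname{Fr}M_n$. We use four standard facts.

**(F1)** The character of $\operatorname{Hom}_{\Sigma_d}([\nu],U^{\otimes d})$ is $s_\nu(x_0,\dots,x_N)$. It is nonzero exactly when $\nu$ has at most $N+1$ parts. If $M^\mu$ is the permutation module on the words in which the $j$th letter occurs $\mu_j$ times, then $\operatorname{Hom}_{\Sigma_d}(M^\mu,U^{\otimes d})\simeq\bigotimes_jS^{\mu_j}U$.

**(F2)** $\operatorname{Fr}([\nu]\otimes\mathbb C[t_1,\dots,t_d])=\Theta_\nu$. Indeed, tensoring with the polynomial ring divides the $m$th power sum by $1-q^m$, and this substitution takes $h_m$ to $\theta_m$.

**(F3)** Let $e_u^\perp$ be the adjoint of multiplication by $e_u$. If $M$ is a $\Sigma_{d+u}$-module, its $\Sigma_u$-anti-invariant part is a $\Sigma_d$-module with characteristic $e_u^\perp\operatorname{Fr}M$. The operator $\mathsf E:=\sum_uv^ue_u^\perp$ is a ring homomorphism, and $\mathsf Eh_m=h_m+vh_{m-1}$.

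**(F4)** For a finitely supported sequence $\alpha$ of natural numbers, put $s_\alpha:=\det(h_{\alpha_j-j+j'})$. This is zero if two of the numbers $\alpha_j-j$ coincide. Otherwise it is $\pm s_\nu$, where $(\nu_j-j)_j$ is the decreasing rearrangement of $(\alpha_j-j)_j$. The same rule, with the same sign, holds for $\Theta_\alpha$. If $f$ is a homogeneous symmetric function and $f_\alpha$ is its coefficient on the monomial with exponents $\alpha$, then $f=\sum_\alpha f_\alpha s_\alpha$, with finitely many nonzero terms. The last identity follows on multiplying $f$ by a Vandermonde determinant.

For a sequence $\alpha$, put
$$\kappa(\alpha):=\sum_j\Big(\binom{\alpha_j}2-(j-1)\alpha_j\Big)=\frac12\sum_j\Big((\alpha_j-j+\tfrac12)^2-(j-\tfrac12)^2\Big).$$
For a partition, this is the sum of the contents of its boxes. The second expression shows that the rearrangement in (F4) preserves $\kappa$.

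Put $D:=\ell r$. For $0\le i\le k$, let $\eta_i:=(r-i,1^i)$, and define integers $c_i^\nu$ by
$$s_{\eta_i}(x_0^\ell,x_1^\ell,\dots)=\sum_{\nu\vdash D}c_i^\nu s_\nu .$$

**Lemma 1.1.1.** *One has*
$$\sum_{\nu\vdash D}c_i^\nu\,q^{(\binom D2-\kappa(\nu))/\ell}\,\Theta_\nu=\sum_{|\beta|=r}\binom{\#\beta-1}iq^{\varepsilon(\beta,0)}\,\Theta_{\ell\beta}.\tag{1}$$

*Proof.* A semistandard tableau of shape $\eta_i$ and content $\beta$ is determined by the $i$ entries below its corner. These can be any $i$ distinct letters occurring in $\beta$, other than the smallest. So (F4) gives
$$\sum_\nu c_i^\nu s_\nu=\sum_{|\beta|=r}\binom{\#\beta-1}is_{\ell\beta}.$$
Apply the linear map $s_\nu\mapsto q^{(\binom D2-\kappa(\nu))/\ell}\Theta_\nu$. By the invariance of $\kappa$, it is given by the same formula on every $s_\alpha$. It remains to note that
$$\binom D2-\kappa(\ell\beta)=\ell^2\sum_{j<j'}\beta_j\beta_{j'}+\ell\sum_j(j-1)\beta_j=\ell\,\varepsilon(\beta,0).\qquad\square$$

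### 1.2. Koszul complexes.

For homogeneous elements $f_1,\dots,f_s$ of a graded ring and a graded module $M$, let $K(f_1,\dots,f_s;M)=M\otimes\bigwedge^\bullet\mathbb C^s$ be the homological Koszul complex. The generator attached to $f_m$ has degree $\deg f_m$, so the differential preserves degrees.

An invertible linear change of the sequence, with coefficients in the ring, gives an isomorphic complex. If part of the sequence is $M$-regular, one may delete that part and divide $M$ by it without changing the homology.

**Lemma 1.2.1.** *Let $R$ be a positively graded polynomial ring over $\mathbb C$, with irrelevant ideal $R_+$. Let $C$ be a bounded complex of finitely generated graded free $R$-modules, with an $R$-linear action of $\Sigma_d$. Suppose that every $H_i(C)$ is free over $R$. Then the $\Sigma_d$-module $H_i(C/\mathfrak mC)$ does not depend, up to isomorphism, on the maximal ideal $\mathfrak m$. Moreover,*
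$$\operatorname{Fr}H_i(C)=\operatorname{Hilb}_R(q)\cdot\operatorname{Fr}H_i(C/R_+C).$$

*Proof.* A bounded complex of projective modules with projective homology is split. So the natural map $H_i(C)/\mathfrak mH_i(C)\to H_i(C/\mathfrak mC)$ is bijective. Each multiplicity module $\operatorname{Hom}_{\Sigma_d}([\nu],H_i(C))$ is a graded direct summand of a free module, hence is free. Both assertions follow. $\square$

### 1.3. The Koszul–BGG complex of a rational Cherednik algebra.

Here $\ell\geq2$. Let $\mathfrak h\subset\mathbb C^D$ be the reflection representation of $\Sigma_D$. We view $\mathbb C[\mathfrak h]$ as the ring of translation-invariant polynomials in $t_1,\dots,t_D$, and write $\bar p_m$ for the $m$th power sum restricted to $\mathfrak h$.

Let $\mathsf H$ be the rational Cherednik algebra of $(\Sigma_D,\mathfrak h)$ with parameter $1/\ell=r/D$. Its standard modules are $M(\nu)=\mathbb C[\mathfrak h]\otimes[\nu]$, with simple quotients $L(\nu)$. The scaling element $\mathbf h\in\mathsf H$ acts on the part of polynomial degree $n$ of $M(\nu)$ by $n+\frac{D-1}2-\frac{\kappa(\nu)}\ell$.

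A polynomial is called *singular* if it is killed by the Dunkl operators
$$\nabla_m=\frac\partial{\partial t_m}-\frac1\ell\sum_{j\neq m}\frac{1-(m\,j)}{t_m-t_j}.$$
There is a unique copy $W$ of $\mathfrak h$ among the singular polynomials of degree $r$ in $\mathbb C[\mathfrak h]$. The next theorem gathers Theorem 1.8, Theorem 1.2 with §3.3, and Theorem 1.4 of [EGL15], in the numbering of the arXiv version.

**Theorem 1.3.1 (Etingof–Gorsky–Losev).**

1. *The Koszul complex $\mathbb C[\mathfrak h]\otimes\bigwedge^\bullet W$, with terms $M((D-i,1^i))$, is a complex of $\mathsf H$-modules. Its $i$th homology is $L(\ell\eta_i)$ for $0\le i\le k$, and is zero for $i>k$.*
2. *The module $L(\ell\eta_i)$ is free of finite rank over $\mathbb C[\bar p_2,\dots,\bar p_r]$.*
3. *As a $\Sigma_D$-module graded by $\mathbf h$, it has the character of $\sum_\nu c_i^\nu M(\nu)$.*

## 2. Koszul homology of power sums on truncated polynomial rings.

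### 2.1. The algebraic problem.

Let $A:=\mathbb C[t]/(t^r)$, so that $A^{\otimes d}=\mathbb C[t_1,\dots,t_d]/(t_1^r,\dots,t_d^r)$. Write $p_m(t):=\sum_jt_j^m$. The object of Section 2 is the graded $\Sigma_d$-module
$$T_i(d):=H_i\,K\big(p_1(t),\dots,p_k(t);A^{\otimes d}\big).$$
It is zero for $i>k$, and it has the following symmetry.

**Lemma 2.1.1.** *For $0\le i\le k$, the $\Sigma_d$-modules $T_i(d)_n$ and $T_{k-i}(d)_{\omega-n}$ are isomorphic.*

*Proof.* The coefficient of $(t_1\cdots t_d)^k$ in a product defines a perfect $\Sigma_d$-invariant pairing on $A^{\otimes d}$, of degree $kd$. Each $p_m$ is self-adjoint for it. The exterior product is a perfect pairing on $\bigwedge^\bullet\mathbb C^k$, of degree $1+\dots+k$. Together they identify the Koszul complex with its dual, up to the stated shifts. Representations of $\Sigma_d$ are self-dual, which finishes the proof. $\square$

### 2.2. The deformed complex when $k+1$ divides the number of variables.

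Let $a_1,\dots,a_r$ be new variables of degree one. Put
$$Q(z):=\prod_{j=1}^r(z-a_j)=z^r+b_1z^{r-1}+\dots+b_r,\qquad R:=\mathbb C[b_1,\dots,b_r]=\mathbb C[p_1(a),\dots,p_r(a)].$$
The algebra $\mathcal A:=R[t]/(Q(t))$ is free of rank $r$ over $R$ and deforms $A$. Its tensor powers are taken over $R$. With $D=\ell r$ variables $t_j$, define
$$f_m:=p_m(t)-\ell\,p_m(a),\qquad C:=K\big(f_1,\dots,f_k;\mathcal A^{\otimes D}\big).$$

We have $\sum_jQ(a_j)=0$ and $f_0=D-\ell r=0$. Expanding $\sum_jQ(t_j)-\ell\sum_jQ(a_j)$ therefore gives, in $R[t_1,\dots,t_D]$,
$$\sum_{j=1}^DQ(t_j)=f_r+\sum_{m=1}^kb_{r-m}f_m.\tag{2}$$

The elements $f_1,\dots,f_r$ are polynomial generators of $R[t_1,\dots,t_D]$ over $\mathbb C[t_1,\dots,t_D]$. So they form a regular sequence with quotient $\mathbb C[t_1,\dots,t_D]$. Let $g_j$ be the image of $Q(t_j)$ in this quotient. The next lemma recognizes the $g_j$ as the singular polynomials of Dunkl [Dun98]; see also [CE03].

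**Lemma 2.2.1.** *If $\ell=1$, all the $g_j$ vanish. If $\ell\geq2$, they span the space $W$ of Section 1.3.*

*Proof.* In the quotient, $Q$ becomes the monic polynomial of degree $r$ whose roots have power sums $p_m(t)/\ell$ for $0\le m\le r$. If $\ell=1$, this polynomial is $\prod(z-t_j)$, and so $g_j=0$.

In general, translating all the $t_j$ translates these roots by the same amount. Hence $g_j\in\mathbb C[\mathfrak h]$. It is homogeneous of degree $r$, and $\sum_jg_j=0$ by (2).

Put $F(z):=\prod_{j=1}^D(1-t_jz)^{1/\ell}$. Comparing logarithms shows that the image of $b_m$ is the coefficient of $z^m$ in $F$. Thus $g_j$ is the coefficient of $z^r$ in $G_j:=F/(1-t_jz)$. For $m\ne j$, the only transposition in $\nabla_m$ that moves $G_j$ is $(m\,j)$, and
$$\frac{\partial G_j}{\partial t_m}=-\frac1\ell\,\frac{zF}{(1-t_mz)(1-t_jz)}=\frac1\ell\,\frac{G_j-G_m}{t_m-t_j}.$$
So $\nabla_mg_j=0$ for $m\neq j$. The relation $\sum g_j=0$ then gives $\nabla_jg_j=0$.

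Let $\ell\geq2$. The value of $g_2$ at $(1,0,\dots,0)$ is $(-1)^r\binom{1/\ell}r\neq0$. So the $g_j$ span a nonzero quotient of the irreducible module $\mathfrak h$, consisting of singular polynomials of degree $r$. This span is $W$. $\square$

**Proposition 2.2.2.** *For $0\le i\le k$, the module $H_i(C)$ is free over $R$, and*
$$\operatorname{Fr}H_i(C)=\sum_{|\beta|=r}\binom{\#\beta-1}iq^{\varepsilon(\beta,0)}\,\Theta_{\ell\beta}.$$

*Proof.* The sequence $Q(t_1),\dots,Q(t_D)$ is regular. Hence $C$ has the same homology as
$$K\big(Q(t_1),\dots,Q(t_D),f_1,\dots,f_k;\ R[t_1,\dots,t_D]\big).$$
Split the span of the first $D$ Koszul generators as $\mathfrak h\oplus\mathbb C$. The invariant generator maps to $\sum_jQ(t_j)$. By (2), a homogeneous $\Sigma_D$-equivariant change of basis replaces this element by $f_r$.

Now divide by the regular sequence $f_1,\dots,f_r$. We find that $H_i(C)$ is the homology of the Koszul complex
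$$\mathbb C[t_1,\dots,t_D]\otimes\textstyle\bigwedge^\bullet\mathfrak h\tag{3}$$
of the map $\mathfrak h\ni(\lambda_j)\mapsto\sum\lambda_jg_j$, with $\mathfrak h$ placed in degree $r$. This identification respects the grading and the action of $\Sigma_D$. The element $p_m(a)\in R$ acts as $p_m(t)/\ell$ for $m\le r$.

Suppose $\ell=1$. Then the differential of (3) is zero, and its terms are free over $R=\mathbb C[t_1,\dots,t_r]^{\Sigma_r}$. By (F2), $\operatorname{Fr}H_i(C)=q^{ri}\Theta_{\eta_i}$. This is the left side of (1), because $\kappa(\eta_i)=\binom r2-ri$.

Suppose $\ell\geq2$. By Lemma 2.2.1, the complex (3) is the complex of Theorem 1.3.1 tensored with $\mathbb C[p_1(t)]$. Thus
$$H_i(C)\simeq L(\ell\eta_i)\otimes\mathbb C[p_1(t)].$$
This module is free over $\mathbb C[p_1(t),\bar p_2,\dots,\bar p_r]=\mathbb C[p_1(t),\dots,p_r(t)]$, that is, over $R$.

Since $\kappa((D-i,1^i))=\binom D2-Di$, the degree on every term of the complex of Theorem 1.3.1 equals $\mathbf h-\frac{D-1}2+\frac1\ell\binom D2$. So Theorem 1.3.1(3) and (F2) show again that $\operatorname{Fr}H_i(C)$ is the left side of (1). In both cases Lemma 1.1.1 concludes. $\square$

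### 2.3. The deformed complex for any number of variables.

Let $d=D-u$, and put
$$R':=\mathbb C[a_1,\dots,a_r]^{\Sigma_{r-u}\times\Sigma_u},$$
where $\Sigma_u$ permutes the last $u$ variables. This is a polynomial ring with Hilbert series $1/((q)_u(q)_{r-u})$, and it is free of rank $\binom ru$ over $R$. Consider the complex of free $R'$-modules
$$C':=K\big(f'_1,\dots,f'_k;\ R'\otimes_R\mathcal A^{\otimes d}\big),\qquad f'_m:=\sum_{j=1}^dt_j^m-\sum_{j=1}^r\mu_ja_j^m .$$
Its reduction modulo $R'_+$ has homology $T_i(d)$.

We shall find $C'$ inside $C$. The tool is the following classical description of the equivariant cohomology of a Grassmannian.

**Lemma 2.3.1.** *The $\Sigma_u$-anti-invariant part of $\mathcal A^{\otimes u}$ is a free $R'$-module of rank one, generated in degree $\binom u2$. On it, $t_1^m+\dots+t_u^m$ acts as $\sum_{j>r-u}a_j^m$.*

*Proof.* Call this part $\mathcal L$. It is isomorphic to $\bigwedge^u_R\mathcal A$, so it is free of rank $\binom ru$ over $R$. As a module over $B:=R[t_1,\dots,t_u]^{\Sigma_u}$, it is generated by the Vandermonde determinant $\Delta$.

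Put $Q_1(z):=\prod_{j\le u}(z-t_j)$, and divide: $Q=Q_1Q_2+\rho$, with $\deg_z\rho<u$. The coefficients of $\rho$ and the non-leading coefficients of $Q_1$ and $Q_2$ are polynomial generators of $B$. So the quotient of $B$ by the coefficients of $\rho$ is the $R$-algebra $R'$, with $Q_1$ corresponding to $\prod_{j>r-u}(z-a_j)$.

In $\mathcal A^{\otimes u}$ we have $\rho(t_j)=Q(t_j)=0$ for all $j$. By Cramer's rule, the coefficients of $\rho$ annihilate $\Delta$. We obtain a surjection $R'\to\mathcal L$ sending $1$ to $\Delta$. Both sides are free over $R$ of the same rank, so this map is bijective. $\square$

**Proposition 2.3.2.** *Every $H_i(C')$ is free over $R'$, and*
$$\operatorname{Fr}H_i(C')=q^{-\binom u2}\,e_u^\perp\operatorname{Fr}H_i(C).$$

*Proof.* Let $\Sigma_u$ permute the last $u$ tensor factors of $\mathcal A^{\otimes D}$. By Lemma 2.3.1, the anti-invariant part of $\mathcal A^{\otimes D}$ is $R'\otimes_R\mathcal A^{\otimes d}$, with degrees raised by $\binom u2$. On it, $f_m$ acts as
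$$\sum_{j\le d}t_j^m+\sum_{j>r-u}a_j^m-\ell\,p_m(a)=f'_m .$$
So, up to this shift, $C'$ is the anti-invariant part of $C$. The character formula follows from (F3).

It also follows that $H_i(C')$ is a graded $R$-direct summand of $H_i(C)$. By Proposition 2.2.2 it is free over $R$. Hence $b_1,\dots,b_r\in R'_+$ form a regular sequence on it, if it is nonzero. As $R'$ is a polynomial ring of dimension $r$, the Auslander–Buchsbaum formula shows that $H_i(C')$ is free over $R'$. $\square$

### 2.4. Solution of the algebraic problem.

**Theorem 2.4.1.** *Let $d\geq0$ and $0\le i\le k$.*

1. *As a $\Sigma_d$-module, $T_i(d)\simeq(M^\mu)^{\oplus\binom ki}$.*
2. *$\operatorname{Fr}T_i(d)=P_{i,d}$.*
3. *The lowest degree of $T_i(d)$ is $w_i$, and that degree contains some $[\nu]$ with at most $i+1$ parts. The highest degree is $\omega-w_{k-i}$, and that degree contains some $[\nu]$ with at most $k-i+1$ parts.*

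*Proof.* By Proposition 2.3.2, Lemma 1.2.1 applies to $C'$.

(1) Specialize $a_1,\dots,a_r$ to distinct complex numbers. Then $\mathcal A^{\otimes d}$ becomes the ring of functions on the set of words $\{a_1,\dots,a_r\}^d$. The complex becomes a direct sum, over these words, of Koszul complexes of scalars.

At a word in which each $a_j$ occurs $\alpha_j$ times, the scalars are $\sum_j(\alpha_j-\mu_j)a_j^m$ for $1\le m\le k$. The same sum vanishes for $m=0$. By the Vandermonde determinant, all the scalars vanish exactly when $\alpha=\mu$. Each word with $\alpha=\mu$ contributes $\bigwedge^i\mathbb C^k$ to the homology, and the other words contribute nothing.

(2) Lemma 1.2.1 and Proposition 2.3.2 give
$$\operatorname{Fr}T_i(d)=(q)_u(q)_{r-u}\,q^{-\binom u2}\,e_u^\perp\operatorname{Fr}H_i(C).$$
Insert Proposition 2.2.2, and apply Lemma A.1 to $f=s_{\eta_i}$. The result is $P_{i,d}$.

(3) The statement on the lowest degree follows from (2) and Lemma B.1. The statement on the highest degree then follows from Lemma 2.1.1. $\square$

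## 3. Cohomology of twisted Green–Griffiths bundles.

### 3.1. A resolution by sums of line bundles.

By GAGA we may work with algebraic sheaves. Let $V$ be the polynomial ring in the variables $X_{j,m}=X_j^{(m)}/m!$, for $0\le j\le N$ and $0\le m\le k$. The variable $X_{j,m}$ has degree $1$ and weight $m$. Put
$$X_j(t):=\sum_mX_{j,m}t^m\in V\otimes A .$$
For $1\le m\le k$, define a derivation $\partial_m$ of $V$ by $\partial_mX_j(t)=t^mX_j(t)$. These derivations commute with each other and with $\mathrm{GL}(U)$. They preserve the degree and kill each $X_j=X_{j,0}$, and $\partial_m$ lowers the weight by $m$.

Let $\mathcal V_{d,n}$ be the sheaf on $\mathbf P^N$ whose sections over $\{X_j\neq0\}$ are the elements of $V[1/X_j]$ of degree $d$ and weight $n$. It is a finite direct sum of line bundles. Each monomial of weight $n$ and degree $b$ in the variables $X_{j,m}$ with $m\geq1$ contributes one summand $\mathcal O(d-b)$. Note that $b\le n$.

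Form the cohomological Koszul complex of $\partial_1,\dots,\partial_k$, with terms
$$\mathcal C^i:=\bigoplus_{1\le m_1<\dots<m_i\le k}\mathcal V_{d,\,n-m_1-\dots-m_i}.$$

**Lemma 3.1.1.** *The sequence $0\to E_{k,n}(d)\to\mathcal C^0\to\dots\to\mathcal C^k\to0$ is exact.*

*Proof.* The first map writes derivatives of affine coordinates as rational functions of the $X_{j,m}$. By symmetry it suffices to work over $\{X_0\ne0\}$. Introduce new coordinates by
$$X_0(t)=X_0\exp\Big(\sum_{m=1}^ky_mt^m\Big),\qquad X_j(t)=X_0(t)\sum_{m=0}^k\xi_{j,m}t^m\quad(1\le j\le N).$$
Then $V[1/X_0]=\mathbb C[X_0^{\pm1}][y_m,\xi_{j,m}]$, and $\partial_m=\partial/\partial y_m$. So $\mathcal C^\bullet$ is a homogeneous component of the polynomial de Rham complex in $y_1,\dots,y_k$, which is exact in positive degrees.

Its kernel in degree zero is $X_0^d$ times the polynomials of weight $n$ in the $\xi_{j,m}=(X_j/X_0)^{(m)}/m!$. These are exactly the sections of $E_{k,n}(d)$ over this chart. $\square$

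For $d\geq0$, put
$$G^i_{d,n}:=\operatorname{Hom}_{\Sigma_d}\big(T_i(d)_n,U^{\otimes d}\big),$$
and put $G^i_{d,n}:=0$ for $d<0$.

**Proposition 3.1.2.** *Let $d\in\mathbb Z$ and $n\geq0$.*

1. *For $i<N$, one has $H^i(\mathbf P^N,E_{k,n}(d))\simeq G^i_{d,n}$.*
2. *There is an injection $G^N_{d,n}\to H^N(\mathbf P^N,E_{k,n}(d))$. It is bijective if and only if $n\le d+N$.*

*All these maps are $\mathrm{GL}(U)$-equivariant.*

*Proof.* The global sections of $\mathcal V_{d,n}$ are the elements of $V$ of degree $d$ and weight $n$. For $d\geq0$, the part of degree $d$ of $V$ is
$$S^d(U\otimes A^*)\simeq\operatorname{Hom}_{\Sigma_d}(A^{\otimes d},U^{\otimes d}),$$
and $\partial_m$ acts on it by precomposition with $p_m(t)$. Hence the complex $H^0(\mathbf P^N,\mathcal C^\bullet)$ has cohomology $G^\bullet_{d,n}$.

A sum of line bundles on $\mathbf P^N$ has cohomology only in degrees $0$ and $N$. So the hypercohomology spectral sequence of $\mathcal C^\bullet$ has two rows. It gives (1), together with an exact sequence
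$$0\to G^N_{d,n}\to H^N(\mathbf P^N,E_{k,n}(d))\to Z\to G^{N+1}_{d,n},$$
where $Z\subset H^N(\mathbf P^N,\mathcal V_{d,n})$ is the common kernel of the $\partial_m$.

If $n\le d+N$, every summand of $\mathcal V_{d,n}$ has degree at least $-N$, and so $Z=0$.

If $n\geq d+N+1$, consider the nonzero Čech class
$$\frac{X_{0,1}^{\,n}}{X_0X_1\cdots X_{N-1}X_N^{\,n-d-N}}\in H^N(\mathbf P^N,\mathcal V_{d,n}).$$
It is killed by $\partial_m$ for $m\geq2$. It is also killed by $\partial_1$, which removes $X_0$ from the denominator. So it lies in $Z$. Its torus character has a negative exponent in $x_N$, and no such character occurs in $G^{N+1}_{d,n}$. Hence it lifts to $H^N(\mathbf P^N,E_{k,n}(d))$, outside the image of $G^N_{d,n}$. $\square$

### 3.2. Proof of the main theorems on projective spaces.

*Proof of Theorem 1.* Combine Proposition 3.1.2(1), Theorem 2.4.1(1) and (F1). For $i>k$ both sides are zero. $\square$

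*Proof of Theorem 2.* For $i<N$, combine Proposition 3.1.2(1), Theorem 2.4.1(2) and (F1). For $i>k$ both sides vanish, since $\#\beta\le k+1$.

It remains to compute the equivariant Euler characteristic. By Lemma 3.1.1, in torus-equivariant $K$-theory,
$$\sum_n[E_{k,n}(d)]\,q^n=[\mathcal O(d)]\prod_{m=1}^k\frac{1-q^m}{\prod_{j'=0}^N\big(1-q^mx_{j'}[\mathcal O(-1)]\big)} .$$
For every $b\in\mathbb Z$, the Euler characteristic of $\mathcal O(b)$ is $\sum_jx_j^b\prod_{j'\neq j}(1-x_{j'}/x_j)^{-1}$. On substituting, the factors with $j'=j$ cancel the numerators $1-q^m$. This gives the sum over $j$ in the statement, and the formula for $H^N$ follows. $\square$

*Proof of Theorem 3.* Assertion (1) follows from Proposition 3.1.2, Theorem 2.4.1(3) and (F1). Assertion (2) follows in the same way from Lemma 2.1.1.

For $d\geq0$ and $2\le i\le k$, the definition of $w_i$ gives
$$w_i\geq\binom{i+1}2+(d-\mu_r)+\mu_1\geq d+i+1 .$$
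Hence, for every $d\in\mathbb Z$,
$$G^i_{d,n}=0\qquad\text{if } i\geq2\text{ and }n\le d+i.\tag{4}$$
Assertion (3) follows from (4) with $i=N$ and Proposition 3.1.2(2).

For (4) of the theorem, put $b:=\lceil n/k\rceil$ and $m:=n+b$. Let $1\le i\le N$. Since $n<(m-i)+i$, Proposition 3.1.2 gives $H^i(\mathbf P^N,E_{k,n}(m-i))\simeq G^i_{m-i,n}$. For $i\geq2$ this vanishes by equation (4).

For $i=1$, use $w_1=1+d-\lfloor d/r\rfloor$. Write $n=k(b-1)+j$ with $1\le j\le k$. Then
$$m-1=r(b-1)+j,\qquad m-2=r(b-1)+j-1 .$$
So $w_1=n+1$ when $d=m-1$, and $w_1=n$ when $d=m-2$. By Theorem 2.4.1(3), (F1) and Proposition 3.1.2,
$$H^1(\mathbf P^N,E_{k,n}(m-1))=0,\qquad H^1(\mathbf P^N,E_{k,n}(m-2))\neq0 .$$
Thus the regularity is exactly $m$. In particular, $E_{k,n}(m)$ is globally generated.

Suppose that $E_{k,n}(m-1)$ were globally generated. For a line $L\subset\mathbf P^N$, its quotient $E_{k,n}L(m-1)$ would be globally generated too. This would force $H^1(L,E_{k,n}L(m-2))=0$, contradicting the case $N=1$ of the nonvanishing above. $\square$

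**Example 3.2.1.** Take $k=2$ and $d=4$, so that $\ell=u=2$, $\mu=(2,1,1)$, $w_1=4$ and $\omega=11$. Modulo $q^6$, the formula reduces to $P_{1,4}\equiv q^4(1-q)\Theta_{(3,1)}$. With the symmetry of Lemma 2.1.1, this gives
$$P_{1,4}=(q^4+q^7)\,s_{31}+(q^5+q^6)\,(s_4+s_{31}+s_{22}+s_{211}).$$
So $H^1(\mathbf P^2,E_{2,n}(4))$ has dimension $15,39,39,15$ for $n=4,5,6,7$, and vanishes for all other $n$. The total is $108=2\cdot6\cdot3\cdot3$, as in Theorem 1.

### 3.3. Complete intersections.

*Proof of Theorem 4.* Let $\pi\colon J_k\mathbf P^N\to\mathbf P^N$ be the scheme of maps $\operatorname{Spec}A\to\mathbf P^N$. The morphism $\pi$ is affine, and $\pi_*\mathcal O=\bigoplus_nE_{k,n}$, the grading coming from the rescaling of $t$.

Let $\mathcal F$ be the vector bundle of rank $cr$ on $J_k\mathbf P^N$ whose fibre at a jet $\varphi$ is
$$\bigoplus_jH^0(\operatorname{Spec}A,\varphi^*\mathcal O(\delta_j)).$$
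It is filtered by the powers of $t$. The graded pieces are the bundles $\pi^*\mathcal O(\delta_j)$, with weights shifted by $0,\dots,k$.

The equations of $Y$ define a rescaling-invariant section of $\mathcal F$ with zero scheme $J_kY$. Since $Y$ is smooth, $J_kY$ has codimension $cr$. So the Koszul complex of this section is a resolution of $\mathcal O_{J_kY}$.

Apply $\pi_*$, twist by $\mathcal O(d)$, and take the part of weight $n$. We obtain an exact sequence
$$0\to\mathcal K_{cr}\to\dots\to\mathcal K_1\to E_{k,n}(d)\to E_{k,n}Y(d)\to0 .$$
Each $\mathcal K_s$ has a finite filtration with quotients $E_{k,n'}(d')$, where $d'\le d-s\min_j\delta_j$ and $n'\geq n-sk$.

Under the hypothesis of (1), we have $d'<0$. Under the hypothesis of (2), we have $n'>kd'+\binom{k+1}2$, which exceeds every degree occurring in the complex that defines $T_\bullet(d')$. In both cases, Proposition 3.1.2 shows that the $\mathcal K_s$ have no cohomology in degrees less than $N$.

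Consequently, the kernel of $E_{k,n}(d)\to E_{k,n}Y(d)$ has no cohomology in degrees at most $N-cr=\dim Y-ck$. So restriction is bijective on $H^i$ for $i<\dim Y-ck$. This proves (1). In case (2), the source of the restriction map vanishes for the same reason of degree. $\square$

## Appendix A.

This appendix computes the effect of $e_u^\perp$ on the series of Proposition 2.2.2. The device, conjugation of a $q$-difference operator by a $q$-exponential, is standard in the theory of the quantum dilogarithm [FK94].

**Lemma A.1.** *Let $f$ be a homogeneous symmetric function of degree $r$, with monomial coefficients $f_\beta$. Then*
$$e_u^\perp\sum_\beta f_\beta\,q^{\varepsilon(\beta,0)}\Theta_{\ell\beta}=q^{\binom u2}\sum_\beta\ \sum_{\substack{|\gamma|=u\\0\le\gamma_j\le\beta_j}}f_\beta\,q^{\varepsilon(\beta,\gamma)}\prod_j\binom{\beta_j}{\gamma_j}_{\!q}\Theta_{\ell\beta-\gamma}.$$

*Proof.* We prove the identity modulo $q^M$, for every $M\geq1$. Terms in which $\beta$ is not supported in $\{1,\dots,M\}$ are divisible by $q^M$, so we discard them.

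Work with power series in $v$ whose coefficients are Laurent polynomials in $z_1,\dots,z_M$ over $\mathbb C((q))$. Define a linear map by
$$\Psi(z^b):=\det(\theta_{b_j+j'})_{1\le j,j'\le M}\qquad(b\in\mathbb Z^M).$$
It is antisymmetric in the $z_j$. With $\rho:=(1,2,\dots,M)$, it satisfies $\Psi(z^{\alpha-\rho})=\Theta_\alpha$. Put
$$\phi(z):=\prod_{m\geq0}(1+vq^m/z),\qquad\Phi:=\prod_j\phi(z_j).$$
By (F3), the homomorphism $\mathsf E$ multiplies $\sum_m\theta_mz^m$ by $\prod_{m\geq0}(1+vq^mz)$. Since a determinant is multilinear in its rows,
$$\mathsf E\,\Psi(G)=\Psi(\Phi G)\quad\text{for every }G.\tag{5}$$

In one variable, define two operators by
$$\mathsf Sz^b:=q^{-b-1}z^{b+\ell},\qquad\tilde{\mathsf S}:=(1+v/z)\,\mathsf S .$$
The relation $\mathsf Sz^{-1}=qz^{-1}\mathsf S$ gives
$$\phi\,\mathsf S=\tilde{\mathsf S}\,\phi,\qquad\tilde{\mathsf S}^m=\prod_{j=0}^{m-1}(1+vq^j/z)\ \mathsf S^m.\tag{6}$$
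Take one copy of these operators for each variable $z_j$. For $|\beta|=r$, the $q$-binomial theorem and (6) yield
$$q^{\ell\binom r2}\,\tilde{\mathsf S}^\beta z^b=q^{\sum_j(-b_j-1)\beta_j+\ell\sum_{j<j'}\beta_j\beta_{j'}}\sum_{0\le\gamma_j\le\beta_j}v^{|\gamma|}\prod_jq^{\binom{\gamma_j}2}\binom{\beta_j}{\gamma_j}_{\!q}\ z^{b+\ell\beta-\gamma}.\tag{7}$$

Take $v=0$ and $b=-\rho$ in (7). This shows that the series to which $e_u^\perp$ is applied is $q^{\ell\binom r2}\Psi(f(\mathsf S)z^{-\rho})$. By (5) and (6), its image under $\mathsf E$ is
$$q^{\ell\binom r2}\,\Psi\big(f(\tilde{\mathsf S})\,\Phi z^{-\rho}\big).$$

The series $\Phi z^{-\rho}$ is $z^{-\rho}$ plus a combination, with coefficients in $\mathbb Z[[q,v]]$, of monomials $z^b$ with $b_j\le-j$ for all $j$ and $b\neq-\rho$. We claim that these other monomials contribute nothing modulo $q^M$.

If two entries of $b$ coincide, the contribution vanishes, because $f$ is symmetric and $\Psi$ is antisymmetric. Otherwise some entry satisfies $b_j<-M$. For the terms with $\beta_j=0$, the $j$th row of the determinant defining $\Psi$ is then zero. For the terms with $\beta_j\geq1$, the right side of (7) is divisible by $q^M$. This proves the claim.

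So only $b=-\rho$ remains. Take the coefficient of $v^u$ in (7), and use $\sum_j\binom{\gamma_j}2=\binom u2-\sum_{j<j'}\gamma_j\gamma_{j'}$. $\square$

## Appendix B.

This appendix finds the first term of the series $P_{i,d}$.

**Lemma B.1.** *Let $d\geq0$ and $0\le i\le k$. Then $P_{i,d}$ is divisible by $q^{w_i}$. Its coefficient of $q^{w_i}$ is a nonempty sum of Schur functions with at most $i+1$ parts.*

*Proof.* We start with a counting statement. Divide a set of $r$ elements into at least $i+1$ nonempty blocks, and mark $m$ of the elements. Call a pair *good* if it contains a marked element and its members lie in different blocks. We claim that the number of good pairs is at least
$$\sum_{j=1}^i\min(m,r-j).$$
Argue by induction on $m$, for all $r$ at once. If some marked element is not alone in its block, delete it. This destroys at least $i$ good pairs and lowers the bound by exactly $i$, so the induction hypothesis applies. Otherwise every pair containing a marked element is good, and there are $\sum_{j=1}^{r-1}\min(m,r-j)$ such pairs. This proves the claim.

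Now consider a term $(\beta,\gamma)$ of $P_{i,d}$ with $\#\beta\geq i+1$; the other terms vanish. Write
$$\varepsilon(\beta,\gamma)=\sum_j(j-1)\beta_j+(\ell-1)\sum_{j<j'}\beta_j\beta_{j'}+\sum_{j<j'}(\beta_j\beta_{j'}-\gamma_j\gamma_{j'}).$$
The first sum is at least $\binom{i+1}2$, with equality only for $\beta=\eta_i$. Take blocks of sizes $\beta_j$. The second sum counts the good pairs when all elements are marked. The third counts them when $\beta_j-\gamma_j$ elements are marked in the $j$th block. Hence
$$\varepsilon(\beta,\gamma)\geq\sum_{j=1}^i\Big(j+(\ell-1)(r-j)+\min(r-u,r-j)\Big)=w_i .$$

At $q=0$, the prefactors and the Gaussian binomials become $1$, and $\Theta_\alpha$ becomes $s_\alpha$. So the coefficient of $q^{w_i}$ is the sum of the $s_\alpha$, with $\alpha=\ell\eta_i-\gamma$, over the $\gamma$ for which $\varepsilon(\eta_i,\gamma)=w_i$.

Such an $\alpha$ is supported on its first $i+1$ entries. It satisfies $\alpha_1\geq\ell-1$, and $\alpha_j\in\{\ell-1,\ell\}$ for $2\le j\le i+1$. So either $\alpha$ is a partition, or $\alpha_{j+1}=\alpha_j+1$ for some $j$, in which case $s_\alpha=0$. In particular, no cancellation occurs.

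It remains to exhibit one partition. Take
$$\alpha=(\mu_1+\dots+\mu_{r-i},\ \mu_{r-i+1},\dots,\mu_r).$$
Then $\gamma=\ell\eta_i-\alpha$ has $\gamma_1=\max(u-i,0)$, and its other entries are $0$ or $1$. Therefore
$$\sum_{j<j'}\gamma_j\gamma_{j'}=\binom u2-\binom{\gamma_1}2=\sum_{j=1}^i\max(u-j,0),$$
and
$$\varepsilon(\eta_i,\gamma)=\sum_{j=1}^i\big(j+\ell(r-j)-\max(u-j,0)\big)=w_i.\qquad\square$$
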